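\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title[Few brackets and optimal dimension in the inverse theorem]{Logarithmically many brackets and optimal dimension in the inverse theorem for the Gowers $U^{s+1}$-norms}
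\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a one-bounded function on $\ZZ/N\ZZ$ with $U^{s+1}$-norm at least $\delta$ has quasipolynomially large correlation with a bracket polynomial phase that uses only $O_s(\log(1/\delta))$ brackets, and with a periodic nilsequence of dimension $O_s(\log^{s-1}(1/\delta))$ and complexity $O_s(1)$. For every $s\ge2$ this dimension is best possible, up to the implied constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}

The inverse theorem says that a bounded function with large Gowers norm correlates with an algebraically structured one. We determine how many parameters the structured function needs, while keeping quasipolynomial bounds elsewhere.

\begin{definition}
A \emph{bracket phase} of degree $s$ with $b$ brackets is a function on $\ZZ$ of the form
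\[
x\mapsto e\big(P(x,n_1,\dots,n_b)\big),\qquad n_j=\lfloor P_j(x,n_1,\dots,n_{j-1})\rfloor .
\]
Here $x$ has weight $1$, each $n_j$ has a weight $w_j\in\{1,\dots,s-1\}$, and $P_j$ and $P$ are real polynomials of weighted degree at most $w_j$ and $s$ respectively.
\end{definition}

Nilsequences are meant in the sense of Manners \cite[Definition 1.1.1 and Appendix C]{Man}. They are the functions $F\circ p$, where $p$ is a polynomial map from the group to a filtered nilmanifold of given degree, dimension and complexity. The \emph{parameter} is the Lipschitz constant of $F$.

\begin{theorem}\label{thm:main}
Fix $s\ge2$. Let $N\ge1$ and $0<\delta\le1/3$, and let $f\colon\ZZ/N\ZZ\to\CC$ satisfy $\|f\|_\infty\le1$ and $\|f\|_{U^{s+1}}\ge\delta$. Then
\[
\big|\EE_{0\le x<N}f(x)\overline{\psi(x)}\big|\ge\exp\big(-\log(3/\delta)^{O_s(1)}\big)
\]
for some function $\psi$ of each of the following kinds:
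\begin{enumerate}
\item[(i)] a bracket phase of degree $s$ with $O_s(\log(1/\delta))$ brackets;
\item[(ii)] a one-bounded nilsequence on $\ZZ/N\ZZ$ of degree $s$, dimension $O_s(\log^{s-1}(1/\delta))$, complexity $O_s(1)$ and parameter $1$.
\end{enumerate}
\end{theorem}

No sacrifice in the other quantities can reduce the order of this dimension.

\begin{theorem}\label{thm:lower}
For each $s\ge2$ there is $c_s>0$ with the following property. Fix $0<\delta\le c_s$ and $\eps,K,M>0$. For all sufficiently large $N$ there is a one-bounded $f\colon\ZZ/N\ZZ\to\CC$ with $\|f\|_{U^{s+1}}\ge\delta$ whose correlation is less than $\eps$ with every one-bounded nilsequence of degree $s$, dimension at most $c_s\log^{s-1}(1/\delta)$, complexity $M$ and parameter $K$.
\end{theorem}

The inverse theorem is due to Green and Tao \cite{GT-U3} for $s=2$ and to Green, Tao and Ziegler \cite{GTZ} in general, following work of Gowers \cite{Gow}. Manners \cite[Theorem 1.1.2]{Man} obtained the first reasonable bounds for all $s$: for prime $N$, dimension $\delta^{-O_s(1)}$, with complexity, parameter and inverse correlation at most doubly exponential. Leng, Sah and Sawhney \cite[Theorem 1.2]{LSS}, building on Leng \cite{Len} and working on an interval, reduced the dimension to $\log(1/\delta)^{O_s(1)}$, with an unspecified exponent, and made the other three quantities quasipolynomial. For $s=2$, Raghavan \cite{Rag} gives correlation $\exp(-\log(1/\delta)^{1+o(1)})$ with a quadratic phase on a Bohr set of rank $\log(1/\delta)^{1+o(1)}$. This correlation is better than ours, while the rank is slightly larger. For quasipolynomial bounds over finite fields, see Mili\'cevi\'c \cite{Mil}.

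In \cite[\S1.4]{Man} it is suggested that logarithmic dimension should be attainable, with everything else quasipolynomial. Our results show that this is true for $s=2$ and false for $s\ge3$, and that it becomes true for all $s$ if one counts brackets instead of dimensions.

\subsection{Theta functions}

The induction needs a stronger statement, with polynomial correlation. It uses a smooth and periodic variant of bracket phases.

\begin{definition}
Let $Z$ be a finite abelian group. Give variables $t_1,\dots,t_b$ integer weights $1\le w_j\le\max(1,s-1)$. Let $P_j$ and $P$ be real polynomials of weighted degree at most $w_j$ and $s$, and let $\theta_j\colon Z\to\RR/\ZZ$ be homomorphisms. Let $\Phi\colon\RR^b\to\CC$ be one-bounded, $1$-Lipschitz and supported on $[-2,2]^b$. A \emph{theta function} of degree $s$ with $b$ brackets is a function $\Theta(z)=\sum_t\Phi(t)e(P(t))$, where the sum is over all $t\in\RR^b$ satisfying
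\begin{equation}\label{eq:cong}
t_j\equiv P_j(t_1,\dots,t_{j-1})+\theta_j(z)\pmod 1\qquad(1\le j\le b).
\end{equation}
\end{definition}

\begin{theorem}\label{thm:theta}
Let $s,n\ge1$ and $0<\delta\le1/3$, and let $Z$ be a finite abelian group with $n$ generators. Suppose $f\colon Z\to\CC$ is one-bounded and $\|f\|_{U^{s+1}}\ge\delta$. Then there is a finite sum $\Psi=\sum_ic_i\Theta_i$ of theta functions of degree $s$, each with $O_{s,n}(\log(1/\delta))$ brackets, such that
\[
\|\Psi\|_\infty\le1,\qquad \big|\EE f\overline\Psi\big|\ge\delta^{O_{s,n}(1)},\qquad \sum_i|c_i|\le\exp\big(\log(3/\delta)^{O_{s,n}(1)}\big).
\]
\end{theorem}

Theorem \ref{thm:main} follows by selecting one $\Theta_i$ and applying Lemma \ref{lem:convert}, which turns $b$ brackets into dimension $O_s(b^{s-1})$. The same lemma and Theorem \ref{thm:lower} show that the number of brackets in Theorem \ref{thm:theta} is optimal.

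\subsection{Multihomomorphisms}

As in \cite{Gow,Man}, the large Fourier coefficients of the derivatives of $f$ define a function $\phi$ of $k=s-1$ variables, whose graph along each axis-parallel line has doubling at most $e^m$ with $m=O_s(\log(1/\delta))$. We prove two results about such functions.

The first (Theorem \ref{thm:structure}) implies that $\phi$ agrees with a polynomial in $O_k(m)$ brackets on a set of quasipolynomial density. This is not enough for an induction on $s$: a quasipolynomial loss at one degree would inflate the number of brackets at the next. We therefore cover $\phi$ by quasipolynomially many such polynomials. The second result (Theorem \ref{thm:search}) selects a correct one at a given point using a bounded number of tests. Each test can be expressed by theta functions with $O_k(m)$ brackets, so the pieces can be reassembled at polynomial cost.

\subsection{Limitations and bounds}

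The ideal statement would give polynomial correlation with a \emph{single} nilsequence of the dimension in Theorem \ref{thm:main}(ii), with polynomial complexity and parameter. We do not prove this; for $s=2$ the question is closely tied to the polynomial Freiman--Ruzsa conjecture over $\ZZ$ (see \cite{GT-equiv}). Our correlation is polynomial only for the combination $\Psi$, and we make no attempt to optimize the exponents in the quasipolynomial bounds.

\subsection{Structure of the paper}

Section \ref{sec:linear} treats functions of one and two variables. Section \ref{sec:structure} proves the structure theorem, Section \ref{sec:search} the selection theorem, and Section \ref{sec:deduction} deduces Theorem \ref{thm:theta}. Appendix \ref{app:nil} contains the passage to nilsequences and the proof of Theorem \ref{thm:lower}.

Besides textbook additive combinatorics \cite{TV}, the inputs are Sanders' Bogolyubov--Ruzsa lemma, the weak polynomial Freiman--Ruzsa theorem, and two Cauchy--Schwarz results from \cite{Man}. Each is stated where it is used. No earlier inverse theorem for $s\ge 2$ is needed.

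\subsection{Notation and definitions}

Implied constants may depend on $s$ or $k$. We write $[k]=\{1,\dots,k\}$ and $e(x)=e^{2\pi ix}$. Density is denoted by $\mu$, the fractional part (taken coordinatewise) by $\{x\}$, and the distance to $\ZZ$ by $\|x\|$. Unless stated otherwise, $N$ is prime, $H=\ZZ/N\ZZ$ is represented by $\{0,\dots,N-1\}$, $\wh H=\frac1N\ZZ/\ZZ$, and $V$ is a real vector space. For $v\in V^n$ and $a\in\RR^n$ we put $v\cdot a=\sum a_jv_j$.

There is a parameter $L\ge10$ throughout. A quantity is \emph{polylogarithmic} if it is at most $(\log L)^{O(1)}$, and $L^*$ denotes the exponential of such a quantity. The exponent may change between occurrences, and in a conclusion it may depend on the exponents in the hypotheses. The number $m\ge1$ and the sizes of all matrices are polylogarithmic. We assume that $N$ exceeds every $L^*$ that arises; this is justified in Section \ref{subsec:red}.

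\emph{Few} means at most $L^*$, and \emph{dense} means of density at least $1/L^*$. A real array is \emph{moderate} if its entries have size at most $L^*$. It is \emph{small} if it is moderate and its entries are rational with a common denominator at most $L^*$. A subspace is small if it is spanned by small vectors. There are few small matrices and subspaces. By Cramer's rule, smallness of subspaces is preserved by sums, intersections, orthogonal complements and small linear maps, and the orthogonal projection $\Pi_U$ onto a small subspace $U$ is small. Small matrices $M$ act on $\wh H^n$, and
\begin{equation}\label{eq:carry}
\{(M\theta)y\}-M\{\theta y\}\ \text{ is a small vector for all }\theta\in\wh H^n,\ y\in H.
\end{equation}
We call such vectors \emph{carries}. They can be made constant by passing to a dense subset.

For $h\in H^k$ and $I\subseteq[k]$, write $h_I=(h_i)_{i\in I}$ and $h_{-i}=h_{[k]\setminus\{i\}}$. An \emph{$i$-line} is obtained by fixing $h_{-i}$. If we draw $n_i$ independent uniform elements of $H$ in each direction $i$, then H\"older's inequality gives
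\begin{equation}\label{eq:grid}
\EE\prod_{h\text{ in the grid}}q(h)\ge(\EE q)^{n_1\cdots n_k}\qquad\text{for }q\colon H^k\to[0,1].
\end{equation}
In particular, a dense $A\subseteq H^k$ contains a point $p$ such that, for a dense set of $h$, all the points $(h_J,p_{J^c})$ lie in $A$. To \emph{choose a base point} is to fix such a $p$ and pass to this set of $h$. For a function $F$ on $A$ we can then define
\[
\partial_IF(h)=\sum_{J\subseteq I}(-1)^{|I\setminus J|}F(h_J,p_{J^c}).
\]
This depends only on $h_I$, it vanishes if $F$ is constant on $i$-lines for some $i\in I$, and $F=\sum_I\partial_IF$. If $F,F'$ depend only on $h_I,h_{I'}$ and $I\cap I'=\emptyset$, then $\partial_{I\cup I'}(FF')=\partial_IF\,\partial_{I'}F'$.

\section{From small doubling to linear structure}\label{sec:linear}

\subsection{Outline of the argument}

A function $\xi\colon B\to V$, where $B\subseteq H$, has \emph{rank} at most $r$ if
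\[
\xi(y)=c+v\cdot\{\theta y\}\qquad(y\in B)
\]
for some $c\in V$, $v\in V^r$ and $\theta\in\wh H^r$. We first show that doubling $e^m$ gives rank $O(m)$ on a dense set. We then describe the linear relations between such expressions, and use this to see how $v$ and $\theta$ can depend on a second variable.

\subsection{A Freiman--Bilu lemma}

The next lemma is a quasipolynomial relative of the Freiman--Bilu theorem \cite{GT-Bilu}. It rests on two results about a finite set $X$ with $|X+X|\le K|X|$.
\begin{itemize}
\item (Sanders \cite[Theorem 1.1]{San}.) In any abelian group, $2X-2X$ contains a proper symmetric coset progression of dimension $O(\log^62K)$ and size at least $\exp(-O(\log^72K))|X|$.
\item (Gowers, Green, Manners and Tao \cite[Theorem 1.3]{GGMT}, via \cite{GMT}.) If $X\subseteq\ZZ^d$, then some affine subspace of dimension $O(\log K)$ contains at least $K^{-O(1)}|X|$ points of $X$.
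\end{itemize}

\begin{lemma}\label{lem:bilu}
Let $B\subseteq B_0\subseteq H$ with $B$ dense, and suppose the graph of $\xi\colon B_0\to V$ has doubling at most $e^m$. Then $\xi$ has rank $O(m)$ on a dense subset of $B$.
\end{lemma}

\begin{proof}
Lift the graph to $\Gamma\subseteq\{0,\dots,N-1\}\times V\subseteq\ZZ\times V$, which has doubling at most $2e^m$, and put $X=\Gamma-\Gamma$. By the Pl\"unnecke--Ruzsa inequalities and Ruzsa's covering lemma, $|2X|\le e^{O(m)}|\Gamma|$ and $4X$ is covered by $e^{O(m)}$ translates of $X$. The ambient group is torsion-free. So Sanders' theorem gives a polylogarithmic $d$, a homomorphism $\pi=(\pi_1,\pi_2)\colon\ZZ^d\to\ZZ\times V$, and a box $C=\prod_i[-l_i,l_i]$ with positive integers $l_i$, such that $\pi$ injects $\ZZ^d\cap C$ into $2X$ and $|\ZZ^d\cap C|\ge N/L^*$.

For $a\ge1$, the sets $X_a=2X\cap\pi(\ZZ^d\cap aC)$ all have size between $N/L^*$ and $L^*N$. Hence $|X_{4a}|\le2|X_a|$ for some $a\le L^*$. The intersection of $X_a+X_a$ with any translate of $X$ has its difference set inside $X_{4a}$. Thus $X_a$ has doubling $e^{O(m)}$.

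Extend $\pi$ linearly to $\RR^d$, and let $W$ be the span of the integer vectors in $\ker\pi\cap4aC$. Let $\Lambda$ and $\bar C$ be the images of $\ZZ^d$ and $aC$ in $\RR^d/W$. Then $X_a$ is Freiman isomorphic, through $\pi$, to a subset of $\Lambda\cap\bar C$. Rounding coefficients in a basis of $W$ drawn from these integer vectors shows that each point of $\Lambda\cap4\bar C$ lifts to $\ZZ^d\cap4a(d+1)C$. So $|\Lambda\cap4\bar C|\le L^*N$.

By the second quoted result, there is $S\subseteq\Lambda\cap\bar C$ of dimension $O(m)$ with $\pi(S)\subseteq2X$ and $|\pi(S)|\ge N/L^*$. Since $|\Gamma-2X|\le L^*N$, some translate of $\pi(S)$ contains the graph of $\xi$ over a dense set $B'\subseteq B$. Fix $x_0\in B'$. We obtain a lattice $\Lambda'\subseteq\Lambda$ of rank $r=O(m)$ and points $n(x)\in\Lambda'\cap2\bar C$ with
\[
\pi(n(x))=(x-x_0,\ \xi(x)-\xi(x_0))\qquad(x\in B').
\]
Let $\Lambda''\subseteq\Lambda'$ be the kernel of $\pi_1\bmod N$, so that $\Lambda'/\Lambda''\cong H$. The sets $n(x)+(\Lambda''\cap2\bar C)$ are disjoint subsets of $\Lambda\cap4\bar C$. Hence $\Lambda''\cap2\bar C$ has few points, and every non-zero vector of $\Lambda''$ has $\bar C$-norm at least $1/L^*$.

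Take a basis $b_1,\dots,b_r$ of $\Lambda''$ that is reduced with respect to the John ellipsoid of $\bar C$. The coordinates $n_j(x)$ of $n(x)$ in this basis are then moderate. Modulo $1$, each coordinate is a character of $\Lambda'/\Lambda''$, so $n_j(x)\equiv\theta_j(x-x_0)$ for some $\theta_j\in\wh H$. The vector $(n_j(x)-\{\theta_jx\})_j$ therefore takes few values. Making it constant proves the lemma, with $v_j=\pi_2(b_j)$.
\end{proof}

\subsection{Linear relations between brackets}

The following is an exact counterpart of the bracket polynomial lemmas of Green and Tao \cite{GT-orbits} and Leng \cite{Len}.

\begin{lemma}\label{lem:span}
Let $B\subseteq H$ be dense and $\theta\in\wh H^n$. Suppose $\tau\colon B\to\RR^n$ is moderate and $\tau(x)-\tau(x')\equiv\theta(x-x')\pmod{\ZZ^n}$ for $x,x'\in B$. Then the span $U$ of these differences is small, and $a\cdot\theta=0$ for every integer vector $a\in U^\perp$.
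\end{lemma}

\begin{proof}
Let $U'\subseteq U$ be spanned by the vectors
\[
j\big(\tau(x)-\tau(x')\big)-\big(\tau(x_1)-\tau(x_2)\big),
\]
where the four points lie in $B$, $2\le j\le2/\mu(B)$ and $j(x-x')=x_1-x_2$. These are small integer vectors. Every pair $x,x'$ occurs, because two of the sets $B+2l(x-x')$ with $0\le l\le1/\mu(B)$ must meet. So the diameter of $\tau(B)$ in $\RR^n/U'$ is at most half of itself, and $U=U'$. Finally $(a\cdot\theta)(x-x')=0$ for some $x\ne x'$, and $N$ is prime.
\end{proof}

\begin{corollary}\label{cor:blocks}
Suppose $v\cdot\{\theta y\}+v'\cdot\{\theta'y\}+v''\cdot\{\theta''y\}$ is constant on a dense set of $y$. (The blocks may have different lengths, or be empty.) Then there are a small subspace $F$ and small matrices $M,M'$ with
\[
\Pi_{F^\perp}v=Mv',\qquad\Pi_F\theta=M'\theta''.
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:span} to $(\{\theta y\},\{\theta'y\},\{\theta''y\})$. Then $(v,v',v'')$ annihilates $U$, and $(\theta,\theta',\theta'')$ annihilates the integer vectors of $U^\perp$. Let $F$ consist of those $a$ for which some $(a,0,a'')$ lies in $U^\perp$. By duality, $F^\perp$ consists of those $a$ for which some $(a,a',0)$ lies in $U$. Applying these descriptions to small bases of $F$ and $F^\perp$ gives $M'$ and $M$.
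\end{proof}

\subsection{Two variables}

The linear algebra in part (i) below is in the spirit of the Furstenberg--Weiss argument in \cite{GTZ}.

\begin{lemma}\label{lem:two}
Let $A\subseteq H^2$ be dense, and suppose that
\begin{equation}\label{eq:rep}
\phi(x,y)=c(x)+v(x)\cdot\{\theta(x)y\}
\end{equation}
on $A$, where $v(x)\in V^n$ and $\theta(x)\in\wh H^n$. Suppose also that each $\phi(\cdot,y)$ has rank at most $m$.
\begin{enumerate}
\item[(i)] There is a small subspace $F$ such that $\Pi_{F^\perp}v$ and $\Pi_F\theta$ are constant on a dense subset of $A$.
\item[(ii)] There are small $2n\times n$ matrices $M,M'$ and a dense subset of $A$ on which \eqref{eq:rep} holds with $(Mv,M'\theta)$ in place of $(v,\theta)$ and a new $c$, and on which $x\mapsto(Mv(x),\{M'\theta(x)\})$ has polylogarithmic rank.
\end{enumerate}
\end{lemma}

\begin{proof}
For a quadruple with $x_1+x_2=x_3+x_4$, write $Dg=g(x_1)+g(x_2)-g(x_3)-g(x_4)$. Call the quadruple \emph{good} if $D\phi(\cdot,y)$ is defined and zero for a dense set of $y$. The graph of $\phi(\cdot,y)$ has a sumset of size at most $2^mN$. So by Cauchy--Schwarz and averaging there are at least $N^3/L^*$ good quadruples. Each member of a good quadruple has a dense fibre in $A$.

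(i) For a good quadruple, apply Corollary \ref{cor:blocks} to the blocks coming from $x_1$, from $(x_2,x_3)$ and from $x_4$. By pigeonholing, the subspace and matrices are the same for $3\eta N^3$ quadruples, where $\eta\ge1/L^*$. For these, $\Pi_{F^\perp}v(x_1)$ is determined by $(x_2,x_3)$, and $\Pi_F\theta(x_1)$ by $(x_2,x_4)$. Call a value of $\Pi_{F^\perp}v$ or $\Pi_F\theta$ popular if it is taken at least $\eta N$ times. At most $2\eta N^3$ of our quadruples have an unpopular value at $x_1$. Hence both values are popular for at least $\eta N$ choices of $x_1$. There are at most $\eta^{-2}$ pairs of popular values, and (i) follows.

(ii) Apply (i), and call the constant values $v_0=\Pi_{F^\perp}v$ and $\theta_0=\Pi_F\theta$. By \eqref{eq:carry}, after fixing a carry and changing $c$ we have
\begin{equation}\label{eq:split}
\phi(x,y)=c(x)+v_0\cdot\{\theta(x)y\}+v(x)\cdot\{\theta_0y\}
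\end{equation}
on a dense set. For each quadruple that is good for this set, $v_0\cdot\{(D\theta)y\}+Dv\cdot\{\theta_0y\}$ is constant on a dense set of $y$. Apply Corollary \ref{cor:blocks} twice, once with the second block empty and once with the third block empty. We get small $F_1,F_2,M_1,M_2$ with
\[
\Pi_{F_1^\perp}v_0=0,\quad\Pi_{F_1}D\theta=M_1\theta_0,\qquad\Pi_{F_2^\perp}Dv=M_2v_0,\quad\Pi_{F_2}\theta_0=0.
\]
We may assume that these are the same for $N^3/L^*$ quadruples. Put $\theta_1=\Pi_{F_1}\theta$ and $v_1=\Pi_{F_2^\perp}v$. The two middle equations show that $D(v_1,\{\theta_1\})$ takes a single value on $N^3/L^*$ quadruples. So the graph of $(v_1,\{\theta_1\})$, restricted to those $x$ with dense fibres, has additive energy at least $N^3/L^*$. By the Balog--Szemer\'edi--Gowers theorem and Lemma \ref{lem:bilu}, this function has polylogarithmic rank on a dense set of such $x$. The two outer equations let us replace $\theta,v$ by $\theta_1,v_1$ in \eqref{eq:split}, after fixing another carry and changing $c$. Take $Mv=(v_0,v_1)$ and $M'\theta=(\theta_1,\theta_0)$.
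\end{proof}

\section{Recovering a polynomial in few brackets}\label{sec:structure}

\subsection{The structure theorem}

Give variables $t_1,\dots,t_b$ non-empty \emph{types} $I_j\subseteq[k]$. In this section and the next, a \emph{monomial} is a product of variables with disjoint types, and its type is their union. The empty product has type $\emptyset$. A \emph{multilinear polynomial} is a linear combination of monomials, with no bound on the coefficients.

\begin{definition}
A \emph{bracket system} of size $b$ on $A\subseteq H^k$ is a tuple of moderate functions $t_j\colon A\to\RR$, with $t_j$ depending only on $h_{I_j}$, that satisfies \eqref{eq:cong} with $z=h$. Here $P_j$ is real and multilinear, its monomials have types contained in $I_j$, and the homomorphism $\theta_j$ depends only on $h_{I_j}$.
\end{definition}

Systems can be concatenated. Also, after a base point is chosen, the functions $t_j(h_J,p_{J^c})$ with $I_j\cap J\ne\emptyset$ form a system with types $I_j\cap J$. So if $F$ is a multilinear polynomial in a system of size $b$, then all the $\partial_IF$ are multilinear polynomials in one system of size at most $2^kb$, and the monomials of $\partial_IF$ have types contained in $I$.

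\begin{theorem}\label{thm:structure}
Let $A\subseteq H^k$ be dense, and let $\phi\colon A\to V$ have rank at most $m$ on every $i$-line, for every $i\in[k]$. Then on a dense subset of $A$, $\phi$ is a multilinear polynomial, with coefficients in $V$, in a bracket system of size $O(m)$.
\end{theorem}

The cases $k\le1$ are immediate. We assume from now on that the theorem holds in fewer than $k$ variables. The proof first economizes on the brackets involving one chosen variable, and then merges the $k$ descriptions so obtained.

\begin{lemma}\label{lem:one}
Under the same hypotheses, let $i\in[k]$. On a dense subset of $A$ we have
\begin{equation}\label{eq:one}
\phi(h)=c_i(h_{-i})+Q_i\big(t^{(i)}(h)\big),
\end{equation}
where $Q_i$ is multilinear and $t^{(i)}$ is a bracket system of polylogarithmic size in which only $O(m)$ variables have a type containing $i$.
\end{lemma}

\begin{proposition}\label{prop:merge}
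Suppose $\phi$ has representations \eqref{eq:one} for all $i\in[k]$ on one dense set. Then for some base point in this set, $\partial_{[k]}\phi$ agrees on a dense subset with a multilinear polynomial in a bracket system of size $O(m)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:structure} assuming Lemma \ref{lem:one} and Proposition \ref{prop:merge}]
Apply the lemma for each $i$ in turn, and then the proposition. The difference $\phi-\partial_{[k]}\phi$ is a signed sum of the functions $\phi(h_J,p_{J^c})$ with $J\ne[k]$. Apply the inductive hypothesis to each of these in turn, on the set of $h_J$ whose fibre in the current set is dense, and concatenate the systems.
\end{proof}

\subsection{One direction at a time}

\begin{proof}[Proof of Lemma \ref{lem:one}]
We may take $i=k$. Write $h=(h',y)$, so that
\[
\phi=c(h')+v(h')\cdot\{\theta(h')y\}
\]
with vectors of length $m$. For $j=1,\dots,k-1$ in turn, apply Lemma \ref{lem:two}(ii) on every dense slice in the variables $(h_j,y)$, and pigeonhole the matrices. Once the carries $\{M'\theta\}-M'\{\theta\}$ are fixed, the rank bounds from earlier directions are preserved. At the end $v$ and $\theta$ have length $2^{k-1}m$, and $(v,\{\theta\})$ has polylogarithmic rank on every line.

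Next apply Lemma \ref{lem:two}(i) in the same way. This gives small subspaces $F_j$ such that $\Pi_{F_j^\perp}v$ and $\Pi_{F_j}\theta$ are constant on $j$-lines. Keep only those $h'$ with dense fibres. By the inductive hypothesis we may assume that $(v,\{\theta\})$ is a multilinear polynomial in a system of polylogarithmic size.

Choose a base point in $H^{k-1}$ and put $v_J=\partial_Jv$ and $\theta_K=\partial_K\{\theta\}$. If $j\in J\cap K$, then $v_J=\Pi_{F_j}v_J$, while $\Pi_{F_j}$ kills $\theta_K\bmod1$. In that case $v_J\cdot\{\theta_Ky\}$ is the product of $v_J$ with a carry. After fixing carries we obtain
\[
\phi=c_k(h')+\sum_{J\cap K=\emptyset}v_J\cdot\{\theta_Ky\}.
\]
To the system describing the $v_J$ and $\theta_K$, adjoin $t_0=\{y/N\}$ with type $\{k\}$. Adjoin also the coordinates of $\{\theta_Ky\}\equiv N\theta_Kt_0$, with type $K\cup\{k\}$. These $O(m)$ variables are the only ones whose type contains $k$.
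\end{proof}

\subsection{Merging the descriptions}

We will write each description as a matrix coefficient of a unipotent group, and find a subgroup on which these coefficients are identical. The common function is then invariant under all $k$ stabilizers. Together the stabilizers generate a subgroup of codimension $O(m)$, and coordinates on the quotient will be the new brackets.

\begin{proof}[Proof of Proposition \ref{prop:merge}]
\textbf{Matrix form.} Consider one of the systems, with its variables ordered by size of type. Let $\cG$ be the group of maps
\[
t\mapsto\big(t_j+R_j(t_1,\dots,t_{j-1})\big)_j
\]
in which $R_j$ is multilinear and its monomials have types contained in $I_j$. Let $G$ be the normal subgroup in which these types are proper subsets of $I_j$. Let $\cG_\ZZ$ and $\Gamma$ be the corresponding groups with integer coefficients. Composing on the right with $t_j\mapsto t_j+R$ adds $R$ to $R_j$ and does not change $R_1,\dots,R_{j-1}$. Hence each coset in $\cG/\cG_\ZZ$ or $G/\Gamma$ has a unique \emph{reduced} element, for which all the $R_j$ have coefficients in $[0,1)$.

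Let $\nu(t)\in E=\bigoplus_{I\subseteq[k]}E_I$ be the vector of all monomials, graded by type, and put $\be=\nu(0)\in E_\emptyset$. The rule $\nu(gt)=g\nu(t)$ realizes $\cG$ as a group of unipotent matrices. Say that a matrix has \emph{degree} $K$ if it maps $E_I$ into $E_{I\cup K}$ when $I\cap K=\emptyset$, and kills $E_I$ otherwise. A product of matrices of degrees $K,K'$ has degree $K\cup K'$, and is zero if $K\cap K'\ne\emptyset$. Every $g\in\cG$ is a sum of components $g_K$ of degree $K$, and $g\in G$ exactly when $g_\emptyset=1$. The Lie algebra $\fg=\bigoplus_{K\ne\emptyset}\fg_K$ of $G$ is spanned by monomial vector fields, so it is small and graded. Only the constant fields move the origin, so
\begin{equation}\label{eq:orbit}
\dim\fg_K\be=|\{j:I_j=K\}|.
\end{equation}
Deleting the components whose degree is not contained in $I$ is a homomorphism $\pi_I\colon G\to G$. It preserves $\Gamma$ and the set of reduced elements. Call a family of matrices $r(h)$ \emph{adapted} if $r(h)_K$ depends only on $h_K$, for every $K$.

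Write the inverse of the map $t\mapsto(t_j-P_j(t))_j$ as $g_0\gamma_0$, with $g_0$ reduced and $\gamma_0\in\cG_\ZZ$. Lift $(\theta_j)_j$ to a linear map $\ZZ^k\to\frac1N\ZZ^b$, and let $g(h)$ be the conjugate by $\gamma_0$ of translation by the image of $h$. The congruences say that $g_0^{-1}t(h)\in g(h)\ZZ^b$. We have $g(h)=\prod_i(1+h_iS_i)$, where the $S_i\in\bigoplus_{K\ni i}\fg_K$ commute and $NS_i$ is integral.

The reduced element $r_0(h)$ of $g(h)\Gamma$ is adapted, since $\pi_Kr_0(h)$ is the reduced element of $\pi_Kg(h)\Gamma$. The vector $r_0(h)^{-1}g_0^{-1}t(h)$ is integral and moderate, and its $j$-th entry depends only on $h_{I_j}$. Compose $r_0(h)$ on the right with translation by this vector. This gives a moderate adapted family $r(h)=g(h)\gamma(h)$, with $\gamma(h)\in\Gamma$ and $\nu(t(h))=g_0r(h)\be$.

Do this for all $k$ systems and take direct sums, keeping the names $E,G,\fg,r,g,\gamma$. Let $\be_i$ be the distinguished vector in the $i$-th summand. Then $\phi=c_i(h_{-i})+\ell_i(r(h)\be_i)$ for some linear map $\ell_i\colon E\to V$ vanishing on the other summands.

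Choose a base point $p$. On adapted families, the operation $\partial r=\sum_K\partial_Kr_K$ is a ring homomorphism. It commutes with the logarithm, and so preserves families in $G$. Put $\rho=\partial r$ and $u=h-p\in\ZZ^k$, and redefine $\ell_i$ to vanish on $E_I$ for $I\ne[k]$. Then $\rho$ is moderate and adapted, and
\begin{equation}\label{eq:rho}
\rho(h)=g^*(u)\gamma^*(h),\qquad g^*(u)=\prod_i(1+u_iT_i),\qquad\partial_{[k]}\phi(h)=\ell_i(\rho(h)\be_i).
\end{equation}
Here the $T_i\in\fg_{\{i\}}$ commute, $NT_i$ is integral, and $\gamma^*(h)\in G$ is an integer matrix. If we choose a new base point within the current dense set, then the new $\rho$ is obtained by applying the new $\partial$ to the old $\rho$, and \eqref{eq:rho} continues to hold.

\smallskip
\textbf{The subgroup.}

\begin{claim}
After $O(1)$ passages to dense subsets and changes of base point, there is a small graded subalgebra $\fg'\subseteq\fg$ with the following properties. Every $\rho(h)$ lies in $G'=\exp\fg'$, and for every $x\in G'$ the value $\ell_i(x\be_i)$ is independent of $i$.
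\end{claim}

\begin{proof}[Proof of claim]
Put $\ell=(\ell_i-\ell_1)_{i\in[k]}$. Call $w\in E_I$ \emph{null} if $\ell(\rho(h)w)=0$ on the current set. Thus $\be=\sum_i\be_i$ is null. Since $\ell(\rho w)=\ell(\rho_{I^c}w)$, null vectors stay null when the base point changes.

Fix $i$ and write $\rho=\rho'(1+\tau_i)$, where $\rho'=\pi_{[k]\setminus\{i\}}\rho$ and $\tau_i\in\bigoplus_{K\ni i}\fg_K$. A change of base point replaces $\tau_i$ by $\partial\tau_i$. With $\gamma'=\pi_{[k]\setminus\{i\}}\gamma^*$, equation \eqref{eq:rho} gives
\[
\tau_i\equiv u_i\gamma'^{-1}T_i\gamma'\pmod{\text{integer matrices}}.
\]
As $\gamma'$ is constant on $i$-lines, Lemma \ref{lem:span} applies to $\tau_i$ on each dense $i$-line. Discard lines so that, on every remaining one, the differences of $\tau_i$ span the same small subspace $U$. Define the small graded subspace
\[
W=\bigoplus_{K\ni i}\big\{X_K:\ X\in U,\ X_{K'}=0\text{ unless }K'\supseteq K\big\},
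\]
and choose a new base point. We check two properties.

(a) \emph{The new $\tau_i$ takes values in $W$.} For $K\ni i$, the matrix $\partial_K\tau_i$ is a signed sum of differences along $i$-lines, so it lies in $U$. Since $\tau_i$ is adapted, the $K'$-component of this matrix vanishes unless $K'\supseteq K$. Its $K$-component is that of the new $\tau_i$.

(b) \emph{If $w\in E_I$ was null and $X_K\in W$ has degree $K$, then $X_Kw$ is now null.} We may assume $I\cap K=\emptyset$. Take $X\in U$ as in the definition of $W$. Differencing $\ell(\rho w)=0$ along $i$-lines gives $\ell(\rho'Xw)=0$, and $\rho'X=\rho X$. Hence the old $\rho$ satisfies
\[
\sum_{K'\supseteq K}\ell(\rho X_{K'}w)=0.
\]
The $K'$-term vanishes if $K'$ meets $I$, and otherwise depends only on $h_{(I\cup K')^c}$. Applying $\partial_{(I\cup K)^c}$ removes all terms except $K'=K$, which proves (b).

Carry out this step for $i=1,\dots,k$, and perform the whole cycle $k$ times. Property (a) survives later changes of base point, so for each $i$ the successive spaces $W$ decrease. Let $W_i$ be the last one, and let $\fg'$ be generated by $W_1,\dots,W_k$. By (a) and the identity $\pi_{[i]}\rho=(\pi_{[i-1]}\rho)(1+\pi_{[i]}\tau_i)$, we have $\rho(h)\in G'$.

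By (b), $X_1\cdots X_l\be$ is null whenever $l\le k$ and the $X_j$ are homogeneous elements of the $W_i$. Longer products vanish. The map $\ell$ kills every null vector, since $\rho$ fixes $E_{[k]}$ pointwise and $\ell$ vanishes on the other $E_I$. So $\ell(x\be)=0$ for all $x$ in the unital algebra generated by the $W_i$, and this algebra contains $G'$.
\end{proof}

Let $\fg''$ be generated by the stabilizers $\{X\in\fg':X\be_i=0\}$ for $i\in[k]$. It is small and graded. By the claim, the function $x\mapsto\ell_1(x\be_1)$ on $G'$ is right-invariant under $\exp\fg''$. For each non-empty $K$, choose $i\in K$ and apply \eqref{eq:orbit} to the $i$-th system. This shows that $\fg''_K$ has codimension $O(m)$ in $\fg'_K$. Hence $\dim(\fg'/\fg'')=O(m)$.

\smallskip
\textbf{The new brackets.} Suppose $\fh\subseteq\fh'$ are small graded subalgebras of $\fg$, and $\fc$ is a small graded complement to $\fh$ in $\fh'$. Solving in order of increasing degree, we can write each $x\in\exp\fh'$ uniquely as $\exp(X)x'$ with $X\in\fc$ and $x'\in\exp\fh$. Call $X$ the \emph{$\fc$-part} of $x$. Then $X_K$ is a polynomial in the entries of $x$ with small coefficients, and each of its terms is a product of entries whose degrees partition $K$. The same holds with the two factors in the opposite order.

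We first factorize $g^*$, in the manner of \cite{GT-orbits}. Use the opposite order for $\fg'\subseteq\fg$, and write $g^*(1,\dots,1)=g_1\exp Y$ with $g_1\in G'$. Let $\sigma_u$ be the endomorphism that multiplies degree $K$ by $u^K=\prod_{i\in K}u_i$. Then $g^*(u)=\sigma_u(g_1)\exp(\sigma_uY)$. Since $g^*(u)=\rho(h)\gamma^*(h)^{-1}$ and $\rho(h)\in G'$, the matrix $\sigma_uY$ is also the $\fc$-part of the integer matrix $\gamma^*(h)^{-1}$. So there is a fixed integer $1\le q\le L^*$ such that $qu^KY_K$ is integral for all $K$ and a dense set of $u$.

Cut the range of $u$ into boxes with sides of length about $L^*$ and apply \eqref{eq:grid} within one of them. This finds in our set all the vertices of a box whose sides are non-zero and at most $L^*$. Alternating sums over its faces show that the entries of $Y$ have a common denominator at most $L^*$. Consequently the matrices
\[
\wt\gamma(h)=\sigma_u(g_1)^{-1}\rho(h)=\exp(\sigma_uY)\gamma^*(h)
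\]
lie in $G'$ and have a common denominator at most $L^*$.

Now take a complement $\fc$ for $\fg''\subseteq\fg'$, with the factors in the original order. Let $X(h)$ and $\wt X(h)$ be the $\fc$-parts of $\rho(h)$ and $\wt\gamma(h)$. Then $X$ is moderate and adapted. In a small graded basis of $\fc$, the coordinates of $q'\wt X(h)$ are integers, for a fixed integer $1\le q'\le L^*$. Since $\wt X$ is also the $\fc$-part of $\sigma_u(g_1)^{-1}\exp X$, we have
\[
\wt X_K=X_K+R_K(u,X).
\]
Here $R_K$ is a combination of monomials of type $K$, if $u_i$ is given type $\{i\}$. It vanishes when $u=0$, so it involves $X_{K'}$ only for $K'\subsetneq K$. Therefore the $k$ functions $u_i/N$ and the $O(m)$ coordinates of $q'X$ form a bracket system. Finally, $\partial_{[k]}\phi=\ell_1(\exp(X)\be_1)$ is a multilinear polynomial in this system.
\end{proof}

\section{Selecting the right polynomial}\label{sec:search}

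\subsection{Outline of the argument}

Fix $A\subseteq H^k$ and an \emph{$m$-multihomomorphism} $\phi\colon A\to\RR$. This means that the restriction of $\phi$ to any $i$-line, for any $i$, extends to a function whose graph has doubling at most $e^m$.

A \emph{bracket polynomial} will mean a function $\psi=Q(t)$, where $Q$ is real and multilinear and $t$ is a bracket system of size $O(m)$ on all of $H^k$. We require that
\begin{equation}\label{eq:generic}
0\le t_j<1,\qquad\EE_h\|t_j(h)\|^{-1/2}\le6\qquad\text{for every }j.
\end{equation}
The second condition will let us smooth out the discontinuities later.

Theorem \ref{thm:structure} covers most of $\phi$ by few bracket polynomials. To find out which one is correct at $h$ we cannot try them all, since that would involve too many brackets. The following definition describes what we can afford.

\begin{definition}
Let $K\subseteq[k]$. A \emph{$K$-search} at $h\in H^k$ is given $h_K$, and draws $O(1)$ independent uniform \emph{samples} from $H$, each attached to a direction. It makes $R=O(1)$ queries, at points $h^1,\dots,h^R$ with $h^R=h$. Each $h^r$ is obtained from $h$ by replacing some coordinates with samples attached to those directions, in a pattern fixed in advance.

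The $r$-th query names a bracket polynomial $\psi_r$ and a set $T_r$ of few real numbers. The answer is $\phi(h^r)-\psi_r(h^r)$ if this is defined and lies in $T_r$; otherwise the search aborts. Finally the search outputs a bracket polynomial $\psi$. All choices may depend on $h_K$, the samples and the earlier answers, but $\psi_r$ and $\psi$ must come from one fixed list of few bracket polynomials.
\end{definition}

\begin{theorem}\label{thm:search}
For any $\eta\ge1/L^*$ there is an $\emptyset$-search with the following property. For uniformly random $h$, the probability that all query points lie in $A$, but the search does not output a $\psi$ with $\psi(h)=\phi(h)$, is at most $\eta$.
\end{theorem}

We will find the monomials of $\psi$ one type at a time, starting with the largest. The part of type $I$ can be recognized after moving in any direction $i\in I$, and in the new position the $i$-th coordinate is known.

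\subsection{Flat functions}

Let $\sigma=\phi-\psi_0$, where $\psi_0$ is a bracket polynomial. For each $a\in H$ and $i\in[k]$,
\begin{equation}\label{eq:tame}
\sigma(h_i+a,h_{-i})-\sigma(h)\ \text{ takes few values on each $i$-line.}
\end{equation}
For $\phi$, the values give disjoint translates of the graph $\Gamma$ inside $2\Gamma-\Gamma$, so there are at most $e^{3m}$ of them. For $\psi_0$, the polynomials $P_j$ and $Q$ are affine in the variables whose type contains $i$, and the other variables are constant on the line. So the increments of the $t_j$ lie in $(-1,1)$ and satisfy a fixed triangular system of congruences. This leaves $2^{O(m)}$ possibilities.

For non-empty $I\subseteq[k]$, say that $\sigma$ is \emph{$I$-flat} on $B\subseteq A$ if there are sets $C_i(h_{-i})$, each of few real numbers, such that
\[
\sigma(h)\in\sum_{i\in I}C_i(h_{-i})\qquad(h\in B).
\]

\begin{lemma}\label{lem:transfer}
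Let $B\subseteq A$, $i\in[k]$ and $\eta\ge1/L^*$. Let $h$ be uniform in $H^k$, and obtain $h'$ by resampling $h_i$. There is $B^+\subseteq A$ with $\PP[h\in B,\ h'\in A\setminus B^+]\le\eta$ such that, for every $I\ni i$, if $\sigma$ is $I$-flat on $B$ then it is $I$-flat on $B^+$.
\end{lemma}

\begin{proof}
Let $B^+$ be the part of $A$ covered by $n=\lceil1/\eta\rceil$ independent random translates of $B$ in direction $i$. A line on which $B$ has density $\beta$ contributes at most $\beta(1-\beta)^n\le\eta$ in expectation, so some choice satisfies the bound. Flatness passes to each translate by \eqref{eq:tame}, and then to their union by taking unions of the sets $C_j$.
\end{proof}

In what follows, $\cU$ is a family of non-empty subsets of $[k]$ that is closed under taking supersets. A polynomial \emph{avoids} $\cU$ if none of its monomials has type in $\cU$.

\begin{lemma}\label{lem:cover}
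Suppose $\sigma$ is $J$-flat on $B\subseteq A$ for all $J\in\cU$, and let $\eta\ge1/L^*$. There are few bracket polynomials avoiding $\cU$ such that $\sigma(h)$ equals one of them for all but $\eta N^k$ points $h\in B$.
\end{lemma}

\begin{proof}
By a greedy argument, it suffices to find one such polynomial that agrees with $\sigma$ on a dense part of any given subset of $B$ of density at least $\eta$. Apply Lemma \ref{lem:bilu} on the dense lines in each direction in turn, and then Theorem \ref{thm:structure}. On a dense subset, $\sigma$ is now a multilinear polynomial in a system of size $O(m)$.

Enumerate the sets in the definition of flatness and pigeonhole the indices. For each $J\in\cU$, this makes $\sigma$ a sum over $i\in J$ of functions of $h_{-i}$. After choosing a base point we get $\sigma=\sum_{J\notin\cU}\partial_J\sigma$. This is a polynomial avoiding $\cU$ in a system $t$ of size $O(m)$.

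It remains to arrange \eqref{eq:generic}. Pigeonhole so that each $t_j$ lies in an interval $[a_j,a_j+\frac12)$. For $j=1,2,\dots$ in turn, choose $\xi_j\in(a_j-\frac12,a_j]$, and extend $t_j$ to $H^k$ as the solution of its congruence in $[\xi_j,\xi_j+1)$. The average of $\EE_h\|t_j-\xi_j\|^{-1/2}$ over $\xi_j$ is at most $4\sqrt2<6$, so we can make it at most $6$. Finally replace $t_j$ by $t_j-\xi_j$. This only introduces monomials of smaller type.
\end{proof}

\subsection{The search}

Theorem \ref{thm:search} is the case $K=\emptyset$, $\cU=\emptyset$, $\psi_0=0$, $B=A$ of the following.

\begin{proposition}
Under the hypotheses of Lemma \ref{lem:cover}, for each $K\subseteq[k]$ there is a $K$-search whose outputs avoid $\cU$, with the following property. The probability that $h\in B$ and all query points lie in $A$, but the search does not output a $\psi$ with $\psi(h)=\sigma(h)$, is at most $\eta$. The pattern of query points depends only on $k$, $K$ and $\cU$.
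\end{proposition}

\begin{proof}
We use downward induction on $|K|$ and, for fixed $K$, on $|\cU|$. The recursion has depth $O(1)$, so all lists remain of size at most $L^*$ and all systems of size $O(m)$.

Suppose first that every $J\notin\cU$ is contained in $K$. The polynomials from Lemma \ref{lem:cover} then depend only on $h_K$, so their values at $h$ are known. One query at $h$, naming $\psi_0$ and this set of values, tells us which to output.

Otherwise there is a maximal $I\notin\cU$ with $I\not\subseteq K$. Fix $i\in I\setminus K$, and let $\cU'=\{J:J\supsetneq I\}\subseteq\cU$. Obtain $h'$ from $h$ by replacing $h_i$ with a fresh sample. The search has two stages.

By Lemma \ref{lem:transfer}, $\sigma$ is $J$-flat for all $J\in\cU'$ on a set $B^+$ with $\PP[h\in B,\ h'\in A\setminus B^+]\le\eta/4$. At $h'$, run the $(K\cup\{i\})$-search for $\sigma$, $B^+$ and $\cU'$, with error $\eta/4$. Its output $\psi'$ belongs to a fixed list, of length $n$ say. When it succeeds, $h'$ lies in
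\[
Z_{\psi'}=\{z\in A:\sigma(z)=\psi'(z)\}.
\]

For each $\psi'$ in the list, let $\psi'_I$ be its part of type $I$. Every other monomial of $\psi'$ has a type not containing $I$. So $\sigma-\psi'_I$ is $I$-flat on $Z_{\psi'}$. By Lemma \ref{lem:transfer}, with $h$ and $h'$ exchanged, it is also $I$-flat on a set $Z_{\psi'}^+$ with
\[
\PP[h'\in Z_{\psi'},\ h\in A\setminus Z^+_{\psi'}]\le\eta/(4n).
\]
No $J\in\cU$ is contained in $I$, so $\sigma-\psi'_I$ is still $J$-flat on $B$ for all $J\in\cU$.

In the second stage, run at $h$ the $K$-search for $\sigma-\psi'_I$, $B\cap Z^+_{\psi'}$ and $\cU\cup\{I\}$, with fresh samples and error $\eta/(4n)$. Add $\psi'_I$ to its output. The result avoids $\cU$, and a union bound over the list gives total error at most $\eta$.
\end{proof}

\section{Deduction of the inverse theorem}\label{sec:deduction}

We prove Theorem \ref{thm:theta} by induction on $s$. The overall scheme is that of \cite[\S5]{Man}: we find a structured function correlating with the $s$-fold derivative of $f$, and sample it along diagonals. The new point is that the inductive hypothesis lets us simulate the search of Section \ref{sec:search} by theta functions.

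\subsection{Reductions}\label{subsec:red}

A character $e(\theta(z))$ equals $\sum_{t\equiv\theta(z)}(1-|t|)_+e(t)$, so it is a theta function with one bracket. The case $s=1$ is therefore the usual $U^2$ inverse theorem.

\begin{lemma}
If Theorem \ref{thm:theta} holds in degree $s$ for groups of prime order, then it holds in degree $s$ in general.
\end{lemma}

\begin{proof}
Write $Z=\prod_{i\le n}\ZZ/N_i\ZZ$, and cut each factor into at most four arcs of diameter at most $N_i/4$. For one product $X$ of arcs, $\|f1_X\|_{U^{s+1}}\ge4^{-n}\delta$. After translating, the arcs start at $0$. Take a prime $N$ with $2|Z|<N<4|Z|$. The map $\iota(z)=\sum_iN_1\cdots N_{i-1}z_i$ is a Freiman isomorphism from $X$ to a subset of $\ZZ/N\ZZ$. It carries $f1_X$ to a function of norm $\gg_n\delta$, for which we obtain some $\Psi'$.

Adjoin variables $t'_i\equiv z_i/N_i$ of weight $1$. Insert a cutoff in $t'$ that equals $1$ on the real box spanned by $X$ and vanishes at distance $\eta<1/4$ from it. In each congruence, replace $\theta_j(\iota(z))$ by the corresponding real linear form in $t'$. We get a one-bounded combination of theta functions on $Z$, whose coefficient sum has grown by a factor $O_n(1/\eta)$. It equals $\Psi'\circ\iota$ on $X$, and its support outside $X$ has density $O_n(\eta)$. Taking $\eta$ to be a suitable power of $\delta$ completes the proof.
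\end{proof}

From now on $s\ge2$, $Z=H$ has prime order, and the theorem is known in degree $s-1$ for all $n$. Put $k=s-1$, $L=10/\delta$ and $m=\lceil C\log(1/\delta)\rceil$, with $C=C(s)$ large. If $N\le L^*$ we can take $\Psi=f$, expanded in characters, since $\EE|f|^2\ge\delta^{2^{s+1}}$. This justifies our standing assumption on $N$.

Let $\cT$ denote the class of combinations of theta functions of degree $s$ with $O(m)$ brackets, whose coefficients have absolute sum at most $L^*$. It is closed under sums of few terms, products of $O(1)$ terms, complex conjugation, and composition with affine maps between groups.

\subsection{Identifying a multihomomorphism}

Write $\Delta_af(x)=f(x)\overline{f(x+a)}$, and $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_k}$ for $h\in H^k$. For $y\in H$ and $\xi\in\wh H$, put
\[
\cS(h,y)=\EE_x\Delta_y\Delta_hf(x),\qquad\wt\cS(h,\xi)=\big|\EE_x\Delta_hf(x)e(\xi x)\big|^2.
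\]
Then $\cS(h,y)=\sum_\xi\wt\cS(h,\xi)e(\xi y)$, $\sum_\xi\wt\cS(h,\xi)\le1$, and $\EE_h\sum_\xi\wt\cS(h,\xi)^2=\|f\|_{U^{s+1}}^{2^{s+1}}$. We use two results of Manners, valid for every one-bounded $f$ on $H$ and every $s\ge2$.

\begin{lemma}[{\cite[Corollary 5.1.3]{Man}}]\label{lem:M1}
Let $A\subseteq H^{s-1}$ and $\kappa\colon A\to\wh H$, and suppose $\wt\cS(h,\kappa(h))\ge\eps$ on $A$. Then for a proportion at least $(\eps\mu(A))^{O(1)}$ of the $s$-dimensional parallelepipeds in $H^{s-1}$, all vertices lie in $A$ and the alternating sum of $\kappa$ over them is zero.
\end{lemma}

\begin{lemma}[{\cite[Lemma 5.5.1]{Man}}]\label{lem:M2}
Suppose $N>s$ and $B\colon H^s\to\CC$ satisfies $|\EE\,\cS\overline B|\ge\eta$, where $0<\eta\le1$. Then $\|f\overline g\|_{U^s}\ge\eta^{O(1)}$ for some $g$ that is a product of $O(1)$ compositions of $B$ with affine maps $H\to H^s$.
\end{lemma}

Let $\eps=\delta^{2^{s+1}}/2$. There are a set $A\subseteq H^k$ of density at least $\eps$ and a function $\kappa$ with $\wt\cS(h,\kappa(h))\ge\eps$ on $A$. Put $\phi=\{\kappa\}$, and shrink $A$ by a constant factor so that $\phi$ lies in an interval of length $2^{-s}$. An alternating sum of $\phi$ of order at most $s$ then vanishes whenever that of $\kappa$ does.

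On an $i$-line where $A$ has density at least $\mu(A)/2$, apply Lemma \ref{lem:M1} with $s=2$ to $\Delta_{h_{-i}}f$. The graph of $\phi$ on this line has additive energy at least $\delta^{O(1)}N^3$. By the Balog--Szemer\'edi--Gowers theorem, it has a subset of size at least $\delta^{O(1)}N$ and doubling at most $\delta^{-O(1)}$. Do this in each direction in turn. We are left with an $m$-multihomomorphism $\phi$ on a set $A$ of density at least $\delta^{O(1)}$.

\subsection{Measuring $\lambda\phi$ modulo one}

The Fourier device in the next proof is the one used for quantum phase estimation \cite{CEMM}.

\begin{lemma}\label{lem:measure}
Let $1/L^*\le\gamma\le1/10$, and let $\Lambda$ be sufficiently large in terms of all other data. For a proportion at least $\delta^{O(1)}$ of $\lambda\in[0,\Lambda]$, there are few non-negative functions $\rho_\beta\in\cT$ on $H^k$, indexed by points $\beta\in\RR/\ZZ$, with $\sum_\beta\rho_\beta\le1$ and such that
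\[
q(h)=1_A(h)\sum_{\|\beta-\lambda\phi(h)\|\le\gamma}\rho_\beta(h)
\]
has mean at least $\delta^{O(1)}$. The two powers of $\delta$ do not depend on $\gamma$.
\end{lemma}

\begin{proof}
Let $n\le L^*$ be a large integer, chosen below. For each $j\in[n]$, as $\Lambda\to\infty$, the mean over $\lambda$ of $\|1_Ae(j\lambda\phi)\|_{U^s(H^k)}^{2^s}$ tends to the proportion of parallelepipeds counted in Lemma \ref{lem:M1}. This is at least $\delta^{O(1)}$. So for a proportion at least $\delta^{O(1)}$ of $\lambda$, the norm is at least $\delta^{O(1)}$ for at least $\delta^{O(1)}n$ values of $j$.

Fix such a $\lambda$. For these $j$, the inductive hypothesis on $H^k$ gives one-bounded functions $F_j\in\cT$ correlating with $1_Ae(j\lambda\phi)$. Adjust their phases, and put $F_j=0$ for the other $j$, so that
\begin{equation}\label{eq:Fj}
\EE_h1_A(h)\,\EE_{j\in[n]}F_j(h)e(-j\lambda\phi(h))\ge\delta^{O(1)}.
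\end{equation}
For $\beta\in\frac1n\ZZ/\ZZ$, set
\[
a_\beta=\EE_jF_je(-j\beta),\qquad a'_\beta=\EE_je(j(\lambda\phi-\beta)),\qquad\rho_\beta=|a_\beta|^2 .
\]
Then $\rho_\beta\in\cT$. By Parseval's identity, $\sum_\beta\rho_\beta\le1$, $\sum_\beta|a'_\beta|^2=1$, and the inner average in \eqref{eq:Fj} equals $\sum_\beta a_\beta\overline{a'_\beta}$. If $\|\beta-\lambda\phi\|>\gamma$ then $|a'_\beta|\le1/(n\gamma)$. By Cauchy--Schwarz, the inner average has modulus at most $q(h)^{1/2}+(n\gamma^2)^{-1/2}$. It suffices to take $n=\lceil\gamma^{-2}\delta^{-C'}\rceil$ with $C'=C'(s)$ large.
\end{proof}

\subsection{Correlation with a sum of theta functions}

\begin{proposition}\label{prop:B}
There is a one-bounded $B\in\cT$ on $H^s$ with $\EE\,\cS\overline B\ge\delta^{O(1)}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:theta} assuming Proposition \ref{prop:B}]
Lemma \ref{lem:M2} gives a one-bounded $g\in\cT$ with $\|f\overline g\|_{U^s}\ge\delta^{O(1)}$. Apply the inductive hypothesis to $f\overline g$ to obtain $\Psi'$, and take $\Psi=g\Psi'$.
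\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:B}]
\textbf{Choice of parameters.} The query points of an $\emptyset$-search lie in a random grid of size $O(1)$. By \eqref{eq:grid}, there is $\eta=\delta^{O(1)}$ such that any $q$ from Lemma \ref{lem:measure} satisfies
\begin{equation}\label{eq:joint}
\EE\prod_{r\le R}q(h^r)\ge4\eta,
\end{equation}
the expectation being over $h$ and the samples. Fix the search from Theorem \ref{thm:search} with this $\eta$.

Let $\chi\colon\RR\to[0,1]$ vanish outside $(0,1)$, equal $1$ on $[\zeta,1-\zeta]$, and be $\zeta^{-1}$-Lipschitz. For a bracket polynomial $\psi=Q(t)$, put $\chi_\psi=\prod_j\chi(t_j)$. Each $h^r$ is uniformly distributed. By \eqref{eq:generic} and a union bound, we can choose $\zeta\ge1/L^*$ so that, with probability at least $1-\eta$, we have $\chi_\psi(h^r)=1$ for all $r$ and all $\psi$ in the list of the search.

For fixed samples, the search is a tree with few branches. Call the samples \emph{separated} if $\|\lambda(a-a')\|\ge4\gamma$ whenever $a\ne a'$ lie in a common set $T_r$ of this tree. For large $\Lambda$, any one pair violates this for a proportion at most $9\gamma$ of $\lambda\in[0,\Lambda]$. By a union bound and Markov's inequality, there are $\gamma\ge1/L^*$ and a value $\lambda$ as in Lemma \ref{lem:measure} for which the samples are separated with probability at least $1-\eta$.

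Remove these two exceptional events, and that of Theorem \ref{thm:search}, from \eqref{eq:joint}. We can then fix separated samples for which
\begin{equation}\label{eq:good}
\EE_h1_{A'}(h)\prod_rq(h^r)\ge\eta.
\end{equation}
Here $A'\subseteq A$ is the set of $h$ for which the search outputs a $\psi$ with $\psi(h)=\phi(h)$ and all the cutoffs above equal $1$. Each $h^r$ is now an affine function of $h$.

\smallskip
\textbf{Simulating the search.} Let $\omega\colon\RR/\ZZ\to[0,1]$ be $\gamma^{-1}$-Lipschitz, with $\omega(x)=1$ for $\|x\|\le\gamma$ and $\omega(x)=0$ for $\|x\|\ge2\gamma$. To a branch with queries $\psi_r$ and answers $a_r\in T_r$, attach the weight
\[
w(h)=\prod_{r\le R}\Big(\chi_{\psi_r}(h^r)\sum_\beta\rho_\beta(h^r)\,\omega\big(\beta-\lambda\psi_r(h^r)-\lambda a_r\big)\Big).
\]
By separation, the $r$-th factor sums to at most $1$ over $a_r\in T_r$. So the weights of all branches sum to at most $1$ at every $h$. If $h\in A'$, then the branch that the search actually follows has weight at least $\prod_rq(h^r)$.

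We also have $w\in\cT$. Indeed, for $\psi_r=Q(t)$, give $t_j$ the weight $|I_j|\le k$ and adjoin one variable $t^*\equiv\lambda Q(t)$ of weight $k$. Then $\chi_{\psi_r}\omega(\beta-\lambda\psi_r-\lambda a_r)$ is the sum, over all solutions of the congruences, of the $L^*$-Lipschitz function
\[
(1-|t^*|)_+\,\omega(\beta-t^*-\lambda a_r)\prod_j\chi(t_j).
\]

\smallskip
\textbf{The function $B$.} As in \cite[\S5.4]{Man}, we make linear phases periodic with a tent function. For $\alpha\in\RR$ and $y\in H$, put
\[
E(\alpha,y)=\sum_{t_0\equiv y/N}(1-|t_0|)_+\,e(N\alpha t_0).
\]
This is one-bounded. Its Fourier coefficient at $\xi\in\wh H$ is $|\EE_{0\le x<N}e((\alpha-\xi)x)|^2$, which is non-negative, and equals $1$ if $\alpha\equiv\xi$. With $\psi$ denoting the output of a branch, define
\[
B(h,y)=\sum_{\text{branches}}w(h)\,\chi_\psi(h)\,E(\psi(h),y).
\]
Then $|B|\le1$. For $\psi=Q(t)$, the phase $NQ(t)t_0$ has weighted degree at most $s$, so $B\in\cT$. By Parseval's identity in $y$, every branch and every $h$ makes a non-negative contribution to $\EE\,\cS\overline B$. If $h\in A'$, the branch actually followed has $\psi(h)\equiv\kappa(h)$, and contributes at least $\eps\prod_rq(h^r)$. By \eqref{eq:good}, $\EE\,\cS\overline B\ge\eps\eta$.
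\end{proof}

\appendix
\section{Nilsequences and the lower bound}\label{app:nil}

\subsection{From theta functions to nilsequences}

The nilmanifold below is independent of the polynomials $P_j$. Their large coefficients are removed by conjugating with an integral element, a device also used in \cite[\S5.4]{Man}.

\begin{lemma}\label{lem:convert}
Let $\Theta$ be a theta function of degree $s\ge2$ with $b\ge2$ brackets on $\ZZ/N\ZZ$, where $N$ is arbitrary.
\begin{enumerate}
\item[(i)] For $0<\eta\le1/2$, $\Theta$ is uniformly within $\eta$ on $\{0,\dots,N-1\}$ of a combination of bracket phases of degree $s$ with $b$ brackets, whose coefficients have absolute sum at most $\eta^{-O(b^2)}$.
\item[(ii)] $\Theta$ is $\exp(b^{O(1)})$ times a one-bounded nilsequence on $\ZZ/N\ZZ$ of degree $s$, dimension $O(b^{s-1})$, complexity $O(1)$ and parameter $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
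(i) Split $\Phi$ into $e^{O(b)}$ pieces, each $O(b)$-Lipschitz and supported in the interior of a cube $\xi+[0,1)^b$. For each $x$, exactly one solution $t(x)$ of \eqref{eq:cong} lies in this cube. Extend the piece periodically and approximate it by a Fej\'er mean. This reduces us to functions $e(P(t(x))+a\cdot t(x))$ with $a\in\ZZ^b$. Lift $\theta_j$ to a real linear function of $x$. Then $t_j=P_j(t)+\theta_j(x)-n_j$, where $n_j=\lfloor P_j(t)+\theta_j(x)-\xi_j\rfloor$. Recursive substitution gives a bracket phase.

(ii) Adjoin $t_{b+1}\equiv P(t)$, of weight $s$, and put $\Phi'=\Phi(t)(1-|t_{b+1}|)_+e(t_{b+1})$. Order the variables by weight. For $i\ge0$, let $G_i$ be the group of maps $t\mapsto(t_j+R_j(t_1,\dots,t_{j-1}))_j$ with $\deg R_j\le w_j-i$. An element $g\in G_0$ lies in $G_i$ exactly when $\deg(R\circ g-R)\le\deg R-i$ for all polynomials $R$. This gives $[G_i,G_{i'}]\subseteq G_{i+i'}$. So $G=G_1$ has a proper filtration of degree $s$.

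The maps $t_j\mapsto t_j+at^\alpha$ with $\deg t^\alpha<w_j$, ordered by $w_j-\deg t^\alpha$, give Mal'cev coordinates on $G$. The integral subgroup $\Gamma$ consists of the maps with integer coefficients. A commutator of two generators involves $O(1)$ variables, so the complexity is $O(1)$. Only one variable has weight $s$, so $\dim G\ll b\cdot b^{s-2}+b^{s-1}$.

As in the proof of Proposition \ref{prop:merge}, write the inverse of $t\mapsto(t_j-P_j(t))_j$ as $g_0\gamma_0$ in $G_0$, where $g_0$ is reduced and $\gamma_0$ is integral. Let $\tau_v$ be translation by $v$, and put $p(x)=\gamma_0\tau_{\theta(x)}\gamma_0^{-1}\Gamma$. The homomorphism $v\mapsto\gamma_0\tau_v\gamma_0^{-1}$ sends $\RR^{b+1}$ into $G$ and $\ZZ^{b+1}$ into $\Gamma$. Hence $p$ is a well-defined polynomial map on $\ZZ/N\ZZ$. We have $\Theta=F\circ p$, where
\[
F(g\Gamma)=\sum_{n\in\ZZ^{b+1}}\Phi'(g_0gn).
\]
At most $5^{b+1}$ terms are non-zero, and for these $|gn|\le\exp(b^{O(1)})$. So $F$ is bounded by $\exp(b^{O(1)})$, and is $\exp(b^{O(1)})$-Lipschitz along the left action of each generating one-parameter subgroup. These subgroups define the metric in \cite[Appendix C]{Man}, and (ii) follows.
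\end{proof}

\subsection{The lower bound}

We compare a standard count of nilsequences with a count of polynomial phases on a progression of logarithmic rank.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
In this proof, constants implied by $\ll$ may depend on everything except $N$.

We first claim that the one-bounded nilsequences of degree $s$, dimension at most $D$, complexity $M$ and parameter $K$ have a uniform $\eps/2$-net of size $\ll N^{C_sD}$. There are finitely many presentations of $G/\Gamma$, and on each the admissible functions $F$ form a compact set. So it is enough to count maps $p$. By \cite[Appendix C]{Man}, $p$ lifts to a polynomial map $\ZZ\to G$, whose coordinates at level $i$ are polynomials of degree at most $i$. Multiplying on the right by $\Gamma$-valued polynomial maps, one level at a time, we may put their coefficients in the binomial basis into $[0,1)$. There are at most $(s+1)D$ such coefficients. The group operations have degree at most $s$ in these coordinates. So changing the coefficients by at most $N^{-s^2-s-1}$ moves $p(x)$ by $o(1)$, uniformly for $0\le x<N$. This proves the claim.

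Now let $r=\lfloor\log(1/\delta)/(s\log3)\rfloor\ge1$ and $n=\lfloor N^{1/(sr)}/2\rfloor$. Base $2n$ digits give a Freiman isomorphism from $\{0,\dots,n-1\}^{sr}$ to a set $X\subseteq\ZZ/N\ZZ$, and $\mu(X)\ge3^{-sr}\ge\delta$ for large $N$. Group the digits of $x\in X$ into vectors $x^1,\dots,x^s\in\ZZ^r$, and put $\Omega(x)=x^1\otimes\dots\otimes x^s$. For $a\in(\RR/\ZZ)^{r^s}$, define
\[
f_a(x)=1_X(x)\,e(a\cdot\Omega(x)).
\]
The phase has degree $s$ in the digits, so $\|f_a\|_{U^{s+1}}=\|1_X\|_{U^{s+1}}\ge\delta$.

Choose $a$ uniformly at random, and let $l=r^{s-1}+r^s$. For any one-bounded $g$,
\[
\EE_a\big|\EE f_a\overline g\big|^{2l}\le\PP\Big[\sum_{j\le l}\Omega(x_j)=\sum_{j\le l}\Omega(y_j)\Big],
\]
where the $x_j$ and $y_j$ are independent and uniform in $X$. Consider the tensors $z_j=x_j^1\otimes\dots\otimes x_j^{s-1}$. If they span $\RR^{r^{s-1}}$, choose a basis among them. The corresponding $r^{s-1}$ vectors $x_j^s$ are then determined by the equation and the other variables. So this case contributes at most $n^{-r^s}$. If they do not span, then at least $r^s$ of them lie in the proper subspace spanned by their predecessors. By the Schwartz--Zippel lemma, this has probability at most $2^l(s/n)^{r^s}$. Markov's inequality now gives
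\[
\PP_a\big[\,|\EE f_a\overline g|\ge\eps/2\,\big]\ll n^{-r^s}\ll N^{-r^{s-1}/s}.
\]
If $c_s$ is small enough, then $D\le c_s\log^{s-1}(1/\delta)$ implies $C_sD<r^{s-1}/s$. A union bound over the net then produces the required $f_a$.
\end{proof}

\end{document}
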